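# The Newton decomposition of the algebraic K-theory of reductive p-adic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bartels and Lück proved that the K-theory of the Hecke algebra of a reductive $p$-adic group is assembled from compact open subgroups when the coefficients are regular. We compute this K-theory with no regularity assumption. The assembly map is always split injective. Its cofiber is a direct sum over the primitive dominant cocharacters $\nu$, and the $\nu$-summand is assembled from Farrell Nil-spectra of compact open subgroups of the Levi subgroup centralizing $\nu$. This holds over every ring containing $1/p$. A version with parabolic subgroups holds for all Hecke categories, and for coefficients in stable $\infty$-categories. Split injectivity extends to all closed subgroups.

## 1. Introduction

For a discrete group, the Farrell–Jones Conjecture describes the K-theory of the group ring as a sum of two parts [Ba, LS]. One is assembled from the finite subgroups. The other consists of Nil-terms and vanishes for regular rings containing $\mathbb Q$.

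Bartels and Lück [BL] proved that, for a reductive $p$-adic group and a Hecke category satisfying their regularity condition (Reg), the compact open subgroups account for the whole K-theory. Without (Reg) they obtain a homotopy colimit of K-theories of controlled categories, indexed by products of orbits with non-open isotropy. They pose its evaluation as an open problem, and they ask for which groups the assembly map is split injective. In this paper we determine the missing summand and prove split injectivity.

### 1.A. Cocharacters and Nil-terms

Let $F$ be a non-archimedean local field with integers $\mathcal O$, uniformizer $\pi$ and residue characteristic $p$. Let $G$ be the group of $F$-points of a connected reductive group. Fix a maximal split torus and a positive chamber. Let $\mathcal D$ be the set of nonzero dominant cocharacters that are not proper multiples of a cocharacter.

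For $\nu\in\mathcal D$ put $z_\nu=\nu(\pi)$. Let $M_\nu$ be the centralizer of $\nu$, and let $P_\nu=M_\nu N_\nu$ be the parabolic subgroup whose unipotent radical is contracted by $z_\nu$. Put $\overline M_\nu=M_\nu/z_\nu^{\mathbb Z}$.

We write $\mathrm{Or}(G)$ for the category of orbits $G/U$ with $U$ compact open. The objects of $\mathrm{Or}(\overline M_\nu)$ are the sets $M_\nu/C$, where $C$ is open, contains $z_\nu$ and is compact modulo $z_\nu^{\mathbb Z}$. Such a group has the form $C^0\rtimes\langle\phi\rangle$ with $C^0$ compact open and $z_\nu\in C^0\phi^m$ for some $m>0$.

If $R$ is a ring containing $1/p$, the Hecke algebra $\mathcal H(C;R)$ is a twisted Laurent ring over $\mathcal H(C^0;R)$. One of its two Farrell Nil-spectra is
$$NK_\nu(C;R)=\operatorname{cofib}\big(K(\mathcal H(C^0;R))\to K(\mathcal H(C^0;R)_\phi[t])\big).$$
Subsection 7.B makes this a functor on $\mathrm{Or}(\overline M_\nu)$.

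### 1.B. The K-theory of Hecke algebras

Our main result has the following consequence.

**Corollary 1.1.** *For every ring $R$ containing $1/p$ there is an equivalence*
$$\operatorname*{hocolim}_{G/U\in\mathrm{Or}(G)}K(\mathcal H(U;R))\ \oplus\ \bigoplus_{\nu\in\mathcal D}\ \operatorname*{hocolim}_{M_\nu/C\in\mathrm{Or}(\overline M_\nu)}NK_\nu(C;R)\ \xrightarrow{\ \simeq\ }\ K(\mathcal H(G;R))$$
*whose restriction to the first summand is the assembly map.*

**Example 1.2.** For $G=\mathrm{SL}_2(F)$ there is only one $\nu$, and $\overline M_\nu\cong\mathcal O^\times$ is compact. So the cokernel of the assembly map in degree $n$ is the Bass Nil-group $NK_n(\mathcal H(\mathcal O^\times;R))$.

Take $F=\mathbb Q_5$ and $R=\mathbb Z[1/5]$. The group ring $A=R[\mathbb Z/4]$ is a direct factor of $\mathcal H(\mathcal O^\times;R)$. Let $a\in\mathbb Q[\mathbb Z/4]$ be half the sum of the group elements. Then $a\notin A$, while $2a,a^2,a^3\in A$. Schanuel's invertible module attached to $1+at$ therefore has order $2$ in $\operatorname{Pic}(A[t])/\operatorname{Pic}(A)$. Since $NK_0(A)$ surjects onto this group, the assembly map is not bijective modulo $5$-torsion. Bijectivity modulo $p$-torsion was suggested as a possibility among the open problems of [BL].

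### 1.C. The main result

In Section 2 we introduce *coefficient systems* $\mathcal M$ for a td-group $G$. Such a system assigns stable categories to the compact open subgroups, with restriction and induction functors satisfying base change. It determines a spectrum $K(G;\mathcal M)$ and an assembly map
$$\mathrm{Asm}(\mathcal M):=\operatorname*{hocolim}_{G/U\in\mathrm{Or}(G)}K(\mathcal M(G/U))\longrightarrow K(G;\mathcal M).\tag{1.3}$$
Every Hecke category with $G$-support gives a coefficient system, and (1.3) is then the $\mathcal C\mathrm{op}$-assembly map of [BL].

A coefficient system also assigns a category to the group $C^0N_\nu$, and $\phi$ acts on this category. Let $NK_\nu(C;\mathcal M)$ be the associated Farrell Nil-spectrum.

**Theorem 1.4 (Newton decomposition).** *Let $G$ be a connected reductive $p$-adic group. For every coefficient system $\mathcal M$ there is an equivalence, natural in $\mathcal M$,*
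$$\mathrm{Asm}(\mathcal M)\ \oplus\ \bigoplus_{\nu\in\mathcal D}\ \operatorname*{hocolim}_{M_\nu/C\in\mathrm{Or}(\overline M_\nu)}NK_\nu(C;\mathcal M)\ \xrightarrow{\ \simeq\ }\ K(G;\mathcal M)$$
*whose restriction to the first summand is (1.3).*

Under (Reg) all the Nil-spectra vanish, so Theorem 1.4 contains the main theorem of [BL]; see Remark 8.1.

**Theorem 1.5 (Split injectivity).** *Let $G$ be a td-group with a proper continuous homomorphism to some $\mathrm{GL}_n(F)$. Then (1.3) is split injective for every coefficient system.*

This covers every group that is, modulo a compact normal subgroup, a closed subgroup of a reductive $p$-adic group.

### 1.D. Comparison with earlier work

Besides [BL], the closest work is Lück's paper [Lü]. It shows that the assembly map becomes bijective after inverting $m$ when $mR=0$, and it treats Artinian rings in low degrees. Tönies [Tö] treats groups of rank one with regular coefficients by Waldhausen's method. The shape and the name of Theorem 1.4 come from He's Newton decomposition of the cocenter of the Hecke algebra [He].

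Geodesics in the building are central here, as in [BL], but we use no controlled algebra. We replace the transfer by a retraction from sheaves on a contractible compactification. We know this idea from the approach of Bartels, Efimov and Nikolaus to assembly maps through categories of sheaves. The compactification is a profinite simplicial version of Werner's [We]. Lemma 3.2 is modelled on [DKR], and Lemma 3.3 on [Wa].

### 1.E. Open problems

We do not prove the $\mathcal C\mathrm{op}$-Farrell–Jones Conjecture for arbitrary td-groups; Section 4 depends on linear algebra over $F$. For closed subgroups we obtain the splitting, but no description of the complement as explicit as Theorem 1.4.

### 1.F. Overview

Sections 2 and 3 set up coefficient systems and attach Nil-terms to directed $G$-graphs. Sections 4 and 5 show that K-theory is controlled by compact open subgroups together with graphs of geodesics. Section 6 turns this into a direct sum decomposition. Section 7 identifies the summands, and Section 8 specializes to Hecke algebras.

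## 2. Coefficient systems

### 2.A. Definition

Categories are $\infty$-categories unless called ordinary, and colimits are homotopy colimits. We write $\mathrm{Cat}^{\mathrm{perf}}$ for small idempotent complete stable categories. Non-connective K-theory $K$ preserves filtered colimits and takes Karoubi sequences, that is, Verdier sequences up to idempotent completion, to fiber sequences [BGT].

A td-group is a second countable, locally compact, totally disconnected group. A $G$-set is *smooth* if its isotropy groups are open, and *proper* if they are compact open.

**Definition 2.1.** A *coefficient system* for $G$ is a functor $\mathcal M\colon\mathrm{Or}(G)^{\mathrm{op}}\to\mathrm{Cat}^{\mathrm{perf}}$, $f\mapsto f^*$, with the following property. Extend $\mathcal M$ to finite unions of orbits by taking products. Then each $f^*$ has a left adjoint $f_!$, and for each pullback square the base change map $f'_!g'^*\to g^*f_!$ is an equivalence. A *morphism* is a natural transformation that commutes with the $f_!$.

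Karoubi sequences and filtered colimits of coefficient systems are understood objectwise. A functor $E$ from coefficient systems to spectra is *localizing* if it preserves filtered colimits and takes Karoubi sequences to fiber sequences.

### 2.B. $G$-categories

A *$G$-category* $Q$ is a small ordinary category with a $G$-action whose objects and morphisms form smooth $G$-sets. Smooth $G$-sets and smooth $G$-posets are examples. Let $\underline Q$ be the presheaf of categories $G/U\mapsto Q^U$ on $\mathrm{Or}(G)$. Put
$$\widehat{\mathcal M}(Q)=\operatorname{Nat}(\underline Q,\operatorname{Ind}\mathcal M),\qquad \mathcal M[Q]=\widehat{\mathcal M}(Q)^\omega .$$
Limits and colimits in $\widehat{\mathcal M}(Q)$ are computed pointwise. So for $u\colon Q\to Q'$, the restriction $u^*$ has a left adjoint $u_!$ preserving compact objects. The *free objects* $x_!c$, for $T\in\mathrm{Or}(G)$, $x\colon T\to Q$ and $c\in\mathcal M(T)$, are compact generators.

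**Lemma 2.2 (Mackey formula).** *Let $x\colon T\to Q$ and $y\colon S\to Q$ with $S,T\in\mathrm{Or}(G)$. Let $W$ be the $G$-set of triples $(t,s,x(t)\to y(s))$. Then $y^*x_!\simeq(\mathrm{pr}_S)_!\,\mathrm{pr}_T^*$, where the right side is a direct sum over the orbits of $W$.*

*Proof.* Let $\mathcal Q$ and $\mathcal E$ be the cartesian fibrations over $\mathrm{Or}(G)$ classified by $\underline Q$ and $\operatorname{Ind}\mathcal M$. Then $\widehat{\mathcal M}(Q)$ consists of the functors $\mathcal Q\to\mathcal E$ over $\mathrm{Or}(G)$ that preserve cartesian edges. The fibration $\mathcal E$ is also cocartesian, with cocomplete fibers. So, on all functors over $\mathrm{Or}(G)$, restriction along $\mathrm{Or}(G)_{/T}\to\mathcal Q$ has a left adjoint, the relative left Kan extension [HTT, §4.3].

Its value at $y$ is a colimit over the category of orbits mapping to $W$. This category has one component for each orbit of $W$, and each component has a terminal object. This gives the formula. By base change the Kan extension preserves cartesian edges, so it is $x_!$. ∎

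Define $(\mathcal M\otimes Q)(T)=\mathcal M[T\times Q]$.

**Lemma 2.3.**

(a) *$\mathcal M\otimes Q$ is a coefficient system, covariant in $Q$, and $(\mathcal M\otimes Q)[Q']=\mathcal M[Q\times Q']$.*

(b) *Objectwise colimits of the presheaves $\underline Q$ give colimits of the $\mathcal M[Q]$ and of the $\mathcal M\otimes Q$.*

(c) *$\mathcal M[Q]$ and $\mathcal M\otimes Q$ preserve Karoubi sequences and filtered colimits in $\mathcal M$.*

*Proof.* (a) By Lemma 2.2, restriction along $T'\times Q\to T\times Q$ takes free objects to finite sums of free objects. The same lemma shows that the required base change maps are equivalences on free objects. Since $\operatorname{Ind}(\mathcal M\otimes Q)$ is the internal hom from $\underline Q$ to $\operatorname{Ind}\mathcal M$, the last formula is the exponential law.

(b) The functor $\operatorname{Nat}$ turns colimits in the first variable into limits. Now pass to left adjoints.

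(c) A morphism of coefficient systems preserves free objects, and Lemma 2.2 gives the claim on filtered colimits. After Ind-completion, the functors in a Karoubi sequence have right adjoints. These commute with the $f^*$, because the functors commute with the $f_!$. So the localization sequence of Ind-categories passes to $\operatorname{Nat}(\underline Q,-)$, and we take compact objects. ∎

Let $*$ be the point, and put $K(G;\mathcal M)=K(\mathcal M[*])$. By (b), $\mathcal M[*]$ is the colimit of the $\mathcal M(T)$ along the $f_!$. This defines (1.3).

A localizing functor $E$ *kills* $Q$ if $E(\mathcal M\otimes Q)=0$ for all $\mathcal M$. Killed $G$-categories are closed under disjoint unions. If $E$ kills $Q'$ and there is a $G$-functor $Q\to Q'$, then $E$ kills $Q$, because $Q$ is a retract of $Q\times Q'$.

### 2.C. Induction

Let $\rho\colon H\to G$ be proper and continuous, and let $\mathcal N$ be a coefficient system for $H$. Then $(\rho_*\mathcal N)(T)=\mathcal N[\rho^*T]$ is a coefficient system for $G$.

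On presheaves of categories, $\rho_*$ has a left adjoint. Its value at $H/J$ is the colimit of the values at $G/U$ over all $U\supseteq\rho(J)$. Since $Q$ is smooth, this left adjoint sends $\underline Q$ to $\underline{\rho^*Q}$. Hence
$$(\rho_*\mathcal N)[Q]\simeq\mathcal N[\rho^*Q],\qquad \rho_*\mathcal N\otimes Q\simeq\rho_*(\mathcal N\otimes\rho^*Q).\tag{2.4}$$

### 2.D. Profinite posets and restriction

Call a $G$-poset *finite* if it is a finite union of proper orbits and each element is comparable with only finitely many others.

**Lemma 2.5.** *Let $Q$ be a finite $G$-poset.*

(a) *An object of $\widehat{\mathcal M}(Q)$ is compact if and only if it is pointwise compact. So $u^*$ preserves compact objects for maps $u$ of finite $G$-posets.*

(b) *If $Q'\subseteq Q$ is invariant and upward closed, then extension by zero and restriction give a Karoubi sequence $\mathcal M[Q']\to\mathcal M[Q]\to\mathcal M[Q\setminus Q']$.*

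(c) *Let $Q\to T\leftarrow T'$ with $T,T'\in\mathrm{Or}(G)$. The left adjoint of $\mathcal M[Q]\to\mathcal M[T'\times_TQ]$ commutes with restriction along maps of finite $G$-posets into $Q$.*

*Proof.* (a) Free objects are pointwise compact by Lemma 2.2. For the converse, note that each orbit in $Q$ is an antichain. Given a pointwise compact $c$, let $x$ be the inclusion of a minimal orbit in its support. The map $x_!x^*c\to c$ is an equivalence on this orbit. Now induct on the upward closure of the support.

(b) By Lemma 2.2, the left adjoints of both restrictions are fully faithful, and the one for $Q'$ is extension by zero.

(c) By base change, the adjunctions between $\mathcal M(S)$ and $\mathcal M(T'\times_TS)$ are natural in $S\to T$. So the left adjoint is computed pointwise. ∎

Let $\Omega$ be the limit of a tower of surjections of finite $G$-posets. Put $\mathcal M\langle\Omega\rangle=\operatorname{colim}\mathcal M[Q]$, the colimit along restrictions over all continuous maps from $\Omega$ to finite $G$-posets $Q$. This is functorial in $\Omega$. In all cases below, compactness shows that every such map factors through a stage of the tower, so the tower computes the colimit. For example, if $J$ is a compact subgroup, then $\mathcal M\langle G/J\rangle=\operatorname{colim}_{U\supseteq J}\mathcal M(G/U)$.

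For a closed subgroup $H$ put $\mathcal M|_H(S)=\mathcal M\langle G\times_HS\rangle$. Let $J\subseteq J'$ be compact open in $H$. Choose a compact open $U\subseteq G$ normalized by $J'$ with $U\cap J'\subseteq J$. Then $G/J\to G/J'$ is a base change of $G/JU\to G/J'U$. So $\mathcal M|_H$ is a coefficient system by Lemma 2.5(c).

**Lemma 2.6.** *If $G/H$ is compact, restriction induces functors $\mathcal M[Q]\to\mathcal M|_H[Q]$. For every closed $H$ we have $(\mathcal M\otimes Q)|_H\simeq\mathcal M|_H\otimes Q$.*

*Proof.* By Lemma 2.2 and base change, a free object on $T\to Q$ restricts to the sum of the free objects on the $H$-orbits of $T$. This sum is finite if $G/H$ is compact.

Applying this to the pairs $J\subseteq U$ gives a functor
$$\operatorname{colim}_{U\supseteq J}\mathcal M[G/U\times Q]\to\mathcal M|_H[H/J\times Q].$$
Its image contains the free objects. It is fully faithful, because each summand in Lemma 2.2 commutes with the colimit over $U$. ∎

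### 2.E. Hecke categories

Let $\mathcal B$ be a Hecke category with $G$-support [BL, Section 3]. Its morphisms have compact supports in $G$, and the support of an object is a compact subgroup. We use two of the axioms.

- A morphism decomposes according to any bi-invariant partition of its support. The decomposition is unique.
- For each finite index subgroup $J\subseteq\operatorname{supp}B$, the object $B$ is a retract of an object with support $J$, by morphisms supported in $\operatorname{supp}B$.

For a smooth $G$-set $T$, the category $\mathcal B[T]$ has objects $(B,x)$ with $\operatorname{supp}B\subseteq G_x$. Its morphisms $(B,x)\to(B',x')$ are those supported in $\{g\mid gx=x'\}$.

**Lemma 2.7.** *The categories $\mathcal M(T)=\operatorname{Perf}\mathcal B[T]$ form a coefficient system. For all smooth $G$-sets $T$ we have naturally $\mathcal M[T]\simeq\operatorname{Perf}\mathcal B[T]$.*

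*Proof.* A map $f\colon S\to T$ in $\mathrm{Or}(G)$ induces a functor $f_!$, whose right adjoint $f^*$ is restriction of modules. If $\operatorname{supp}B$ fixes $f^{-1}(y)$ pointwise, the first axiom gives
$$f^*(B,y)\cong\bigoplus_{x\in f^{-1}(y)}(B,x).$$
By the second axiom, every object is a retract of one with such small support. So $f^*$ preserves perfect objects, and base change is visible from the formula.

Lemma 2.3(b) provides a functor $\mathcal M[T]\to\operatorname{Perf}\mathcal B[T]$, and its image generates. Take objects $(B,s)\in\mathcal B[S]$ and $(B',s')\in\mathcal B[S']$, where $S,S'$ are proper orbits over $T$. Decompose a morphism $B\to B'$ in $\mathcal B[T]$ according to the orbit of $(s',gs)$ in $S'\times_TS$, for $g$ in its support. By the displayed formula, the summands are those of Lemma 2.2. So the functor is fully faithful. ∎

## 3. Graphs and Nil-terms

### 3.A. Recurrent morphisms

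A morphism $x\to y$ of a $G$-category $Q$ is *recurrent* if there is a morphism $y\to gx$ for some $g\in G$. The recurrent morphisms form a $G$-subcategory $Q^{\mathrm{rec}}$ containing all objects.

**Lemma 3.1.** *The map $K(\mathcal M[Q^{\mathrm{rec}}])\to K(\mathcal M[Q])$ is an equivalence.*

*Proof.* The existence of morphisms defines a preorder on the orbits of objects. The category $Q^{\mathrm{rec}}$ is the disjoint union of the full subcategories $Q_i$ on its equivalence classes. By Lemma 2.2, each $\mathcal M[Q_i]\to\mathcal M[Q]$ is fully faithful, and maps between two different images go in at most one direction, compatibly with the preorder. So any finitely many of them form a semiorthogonal decomposition of the subcategory they generate. Apply additivity and pass to the colimit. ∎

### 3.B. Nil-terms

Let $\Phi$ be a colimit preserving endofunctor of a compactly generated stable category $\mathcal C$. Let $\operatorname{Alg}(\Phi)$ be the category of pairs $(c,\alpha\colon\Phi c\to c)$. The free algebra on $c$ is $\bigoplus_{n\ge0}\Phi^nc$. The functor $\epsilon(c,\alpha)=\operatorname{cofib}\alpha$ is a retraction of the free algebra functor. Put
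$$NK(\Phi)=\operatorname{fib}\big(K(\epsilon)\colon K(\operatorname{Alg}(\Phi)^\omega)\to K(\mathcal C^\omega)\big).$$
For an autoequivalence $\Phi$ this is a Farrell Nil-spectrum.

**Lemma 3.2.** *Let $a\colon\mathcal C\to\mathcal C'$ and $b\colon\mathcal C'\to\mathcal C$ preserve colimits and compact objects. Then $\bar a(c,\alpha)=(ac,a\alpha)$ induces an equivalence $NK(ba)\to NK(ab)$.*

*Proof.* The functors $\bar a$ and $\bar b$ preserve free algebras and commute with $\epsilon$. With $\Phi=ba$, the functor $\bar b\bar a$ sends $(c,\alpha)$ to $(\Phi c,\Phi\alpha)$. The map $\alpha$ is a natural transformation from this functor to the identity.

Its cofiber is $\epsilon(c,\alpha)$ with zero structure map. Indeed, the identity of $\Phi c$ is a diagonal in the square defining this transformation, and it provides a natural nullhomotopy. By additivity, $\mathrm{id}-K(\bar b\bar a)$ factors through $K(\epsilon)$. So $\bar b\bar a$ induces the identity on the homotopy groups of $NK(ba)$. The argument for $\bar a\bar b$ is the same. ∎

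A *$G$-graph* $\Gamma$ is a pair of maps $s,t\colon\Gamma_1\to\Gamma_0$ of smooth $G$-sets. We also write $\Gamma$ for its category of paths. An object of $\widehat{\mathcal M}(\Gamma)$ is an object $c\in\widehat{\mathcal M}(\Gamma_0)$ with a map $s^*c\to t^*c$. Thus $\widehat{\mathcal M}(\Gamma)=\operatorname{Alg}(t_!s^*)$, and $\epsilon$ is a natural retraction of $\mathcal M\otimes\Gamma_0\to\mathcal M\otimes\Gamma$.

For localizing $E$ define the *reduced part*
$$(\mathsf R_\Gamma E)(\mathcal M)=\operatorname{fib}\big(E(\mathcal M\otimes\Gamma)\xrightarrow{\epsilon}E(\mathcal M\otimes\Gamma_0)\big).$$
It is also the cofiber of $E(\mathcal M\otimes\Gamma_0)\to E(\mathcal M\otimes\Gamma)$. The functor $\Gamma\to*$ induces a natural map $\mathsf R_\Gamma E\to E$.

### 3.C. The line

Let $G$ act on $\mathbb Z$ through a continuous homomorphism $\chi\colon G\to\mathbb Z$. Let $\Lambda_\pm$ be the graph on $\mathbb Z$ with edges $n\to n\pm1$. Let $Z$ be the zigzag with edges $v_n\to e_n\leftarrow v_{n+1}$. Collapsing one of the two kinds of edges gives $G$-functors $Z\to\Lambda_\pm$.

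**Lemma 3.3.** *For localizing $E$, the spectrum $E(\mathcal M)$ is the pushout of*
$$E(\mathcal M\otimes\Lambda_-)\leftarrow E(\mathcal M\otimes Z)\to E(\mathcal M\otimes\Lambda_+).$$

*Proof.* Compact subgroups act trivially on these graphs. So at each $G/U$ we are looking at ordinary diagrams in $\operatorname{Ind}\mathcal M(G/U)$.

The functors from $Z$ to $\Lambda_+$, $\Lambda_-$ and $*$ are localizations. The kernels $\mathcal N_\pm$ of the first two induced functors are generated by the cofibers of the maps of free objects along the collapsed edges. Together they generate the kernel of the third.

The cofiber along $v_n\to e_n$ is supported on $\{v_n,e_{n-1}\}$, with the identity as structure map. It therefore inverts every edge of the other kind, and the same holds with the two kinds exchanged. So $\mathcal N_+$ and $\mathcal N_-$ are mutually orthogonal, and the third kernel is $\mathcal N_+\times\mathcal N_-$. The claim follows. ∎

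## 4. The compactified building

Let $V$ be a nonzero finite-dimensional $F$-vector space. A *periodic chain* is a nonempty set of nonzero finitely generated $\mathcal O$-submodules of $V$ that is totally ordered by inclusion and stable under $\pi^{\pm1}$. A *flag group* in $\mathrm{GL}(V)$ is the stabilizer of a flag $0=V_0\subsetneq\dots\subsetneq V_r=V$ together with a periodic chain of lattices in each $V_j/V_{j-1}$.

**Proposition 4.1.** *Let $E$ be a localizing functor for $\mathrm{GL}(V)$. If $E\circ\iota_*=0$ for the inclusion $\iota$ of every flag group, then $E=0$.*

### 4.A. A profinite simplicial complex

Let $\Sigma$ be the poset of periodic chains. The members of a chain are lattices in a common subspace, and they form finitely many homothety classes, its *vertices*. The group $\mathrm{GL}(V)$ has finitely many orbits on $\Sigma$.

Fix a lattice $L_0$. Each homothety class has exactly one *normalized* member $L$, with $L\subseteq L_0$ and $L\not\subseteq\pi L_0$. So a periodic chain is the same as a finite chain $L_1\subsetneq\dots\subsetneq L_m$ of normalized modules with $\pi L_m\subseteq L_1$.

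Let $\Sigma_k$ be the finite poset of chains whose normalized members contain $\pi^kL_0$. The rule $L\mapsto L+\pi^kL_0$ defines retractions $r_k\colon\Sigma\to\Sigma_k$, and $\Sigma=\lim_k\Sigma_k$. Note that $\Sigma_0$ is a point. If $r'_k$ is defined using another lattice, then $r_k=r_kr'_{k'}$ for large $k'$. So the profinite topology on $\Sigma$ does not depend on $L_0$, and $\mathrm{GL}(V)$ acts continuously.

Let $G\to\mathrm{GL}(V)$ be a continuous surjection. Let $U\subseteq G$ be compact open, and choose $L_0$ to be $U$-invariant.

**Lemma 4.2.** *The functor $r_k^*\colon\mathcal M[G\times_U\Sigma_k]\to\mathcal M[G\times_U\Sigma_{k+1}]$ is fully faithful.*

*Proof.* Remove the vertices of $\Sigma_{k+1}$ that are not in $\Sigma_k$, in order of increasing colength in $L_0$. At step $j$, send each such vertex $L$ of colength $j$ to $L'=L+\pi^kL_0$. Call this map $q$.

A chain $\sigma$ present at step $j$ contains at most one such $L$. Its larger members have smaller colength, so they lie in $\Sigma_k$ and contain $L'$. If $L$ is its largest member, then $\pi L'=\pi L+\pi^{k+1}L_0$ is contained in its smallest member. Hence $\tau(\sigma)=\sigma\cup q(\sigma)$ is again a periodic chain.

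So $q$ is a $U$-equivariant retraction of posets, and it factors as $\tau$ followed by the restriction of $q$ to the image of $\tau$. The first map is a closure operator, hence left adjoint to an inclusion. The second is right adjoint to an inclusion. Equivariant adjunctions induce adjunctions on $\widehat{\mathcal M}$, so restriction along either map is fully faithful. Finally, $r_k$ is the composite of the maps $q$. ∎

### 4.B. Proof of Proposition 4.1

**Lemma 4.3.** *Let $G\to\mathrm{GL}(V)$ be as above and let $E$ be localizing for $G$. If $E\circ\iota_*=0$ for the inclusion $\iota$ of every stabilizer $G_\sigma$, $\sigma\in\Sigma$, then $E=0$.*

*Proof.* For a closed, invariant, downward closed subset $\Xi\subseteq\Sigma$ put $\mathcal M^\Xi(T)=\mathcal M\langle T\times\Xi\rangle$. Thus
$$\mathcal M^\Xi(G/U)=\operatorname{colim}_k\mathcal M[G\times_Ur_k\Xi].$$
By Lemma 2.5(c) these are coefficient systems, and restrictions between them are morphisms.

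*Step 1: $\mathcal M$ is a retract of $\mathcal M^\Sigma$.* By Lemma 4.2, all transition functors for $\mathcal M^\Sigma(G/U)$ are fully faithful. So the constant diagram functor $\mathcal M(G/U)\to\mathcal M^\Sigma(G/U)$ is fully faithful. It has a left adjoint, which can be computed at any finite stage. These left adjoints commute with the $f_!$ formally, and with the $f^*$ by Lemma 2.2. They form the required retraction.

*Step 2: $E(\mathcal M^\Xi)=0$.* We induct on the number of orbits in $\Xi$. Let $m$ be the largest number of vertices of a chain in $\Xi$. The chains with $m$ vertices form an open subset of $\Xi$. By Baire's theorem it contains an open orbit $O$, and $O$ is homeomorphic to some $G/G_\sigma$. The complement $\Xi'=\Xi\setminus O$ is closed and downward closed.

Put $D_k=r_k\Xi\setminus r_k\Xi'$. An element of $r_k\Xi$ with fewer than $m$ vertices is the image of a chain with fewer than $m$ vertices, so it lies in $r_k\Xi'$. Therefore $D_k$ is an upward closed antichain. By Lemma 2.5(b), the morphism $\mathcal M^\Xi\to\mathcal M^{\Xi'}$ is a Karoubi quotient. Its kernel at $G/U$ is $\operatorname{colim}_k\mathcal M[G\times_UD_k]$.

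The preimages $O_k\subseteq\Xi$ of the $D_k$ are compact open and $U$-invariant, and they increase to $O$. The colimit is therefore $\operatorname{colim}_k\mathcal M\langle G\times_UO_k\rangle$, with extension by zero as transition functors. Restriction to the orbits identifies it, naturally in $G/U$, with the direct sum of the values of $\mathcal M\langle-\rangle$ on the orbits of $G/U\times O$. So the kernel is $\iota_*(\mathcal M|_{G_\sigma})$, on which $E$ vanishes. ∎

*Proof of Proposition 4.1.* Let $H$ be the stabilizer of a partial flag $V_1\subset\dots\subset V_j\ne V$ with periodic lattice chains in its graded pieces. Then $H$ surjects onto $\mathrm{GL}(V/V_j)$. The stabilizer in $H$ of a periodic chain in $V/V_j$ is a group of the same kind with one more step. Apply Lemma 4.3 by induction on $\dim V/V_j$. ∎

## 5. Descent to geodesics

### 5.A. Geodesic graphs

Let $G$ act isometrically on a CAT(0) space $Y$ with compact open point stabilizers. For $\ell>0$ define a $G$-graph $\Gamma_\ell(Y)$ as follows. Its vertices are the geodesics $[0,\ell]\to Y$. Its edges are the geodesics $[0,2\ell]\to Y$, directed from their first half to their second half.

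Local geodesics in $Y$ are geodesics [BH, II.1.4]. So a path of $n$ edges is a geodesic of length $(n+1)\ell$.

An element $g$ is *periodic* for a graph if there is a path of positive length from some vertex $a$ to $ga$. For $\Gamma_\ell(Y)$, the translates of such a path under the powers of $g$ form an axis of $g$. So $g$ is hyperbolic. Its axes are parallel [BH, II.6.8], and we write $g^+$ for their common forward endpoint.

Let $X$ be the extended building of $\mathrm{GL}(V)$, the space of norms on $V$. Let $\Theta$ be the disjoint union of the objects of $\mathrm{Or}(\mathrm{GL}(V))$ and the graphs $\Gamma_\ell(X)$, $\ell>0$. **For the rest of Sections 5 and 6, $G$ is a td-group with a proper continuous homomorphism to $\mathrm{GL}(V)$.** We regard $\Theta$ as a $G$-category.

**Theorem 5.1.** *For every coefficient system, the map*
$$\operatorname*{colim}_{[n]\in\Delta^{\mathrm{op}}}K(\mathcal M[\Theta^{n+1}])\to K(G;\mathcal M)$$
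*is an equivalence.*

We use the Farrell–Jones Conjecture for free abelian groups in the following form, due to Bunke, Kasprowski and Winges [BKW]. If $A\cong\mathbb Z^r$ acts on $\mathcal C\in\mathrm{Cat}^{\mathrm{perf}}$, then
$$\operatorname*{colim}_{A/B}K(\mathcal C_{hB})\xrightarrow{\ \simeq\ }K(\mathcal C_{hA}),\tag{5.2}$$
where the colimit is over the orbit category of the cyclic subgroups $B$, including the trivial one.

*Proof of Theorem 5.1.* Let $D_G$ be the cofiber of the map. It is a localizing functor. It kills $\Theta$, since the simplicial object acquires an extra degeneracy after multiplying by $\Theta$. By (2.4) we have $D_G\circ\rho_*=D_H$ for proper $\rho\colon H\to G$. So it suffices to treat $\mathrm{GL}(V)$, and by Proposition 4.1 it suffices to treat a flag group $H$.

Split the flag as $V=\bigoplus_jW_j$. A periodic lattice chain $(L_i)_{i\in\mathbb Z}$ in $W_j$ with $\pi L_i=L_{i+e}$ defines the norm $\alpha_j$ that has value $|\pi|^{i/e}$ on $L_i\setminus L_{i+1}$. The stabilizer of the chain rescales this norm. The logarithms of the scaling factors define a homomorphism from $H$ onto a lattice $A\subset\mathbb R^r$. Its kernel $H^0$ is the union of an increasing sequence of compact open subgroups $J_i$.

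The norms $x_t=\max_je^{t_j}\alpha_j$, $t\in\mathbb R^r$, form a flat in $X$. Block diagonal elements of $H$ act on it by translations. Any compact subgroup of $H^0$ fixes $x_t$ once all differences $t_{j+1}-t_j$ are large.

We have $\mathcal M[A/B]=\mathcal M[A]_{hB}$ by Lemma 2.3(b). Applying (5.2) to each $\mathcal M\otimes\Theta^n$ gives
$$D_H(\mathcal M)\simeq\operatorname*{colim}_{A/B}D_H(\mathcal M\otimes A/B).$$
Also $D_H(\mathcal M\otimes A/B)=D_{H'}(\mathcal M|_{H'})$, where $H'$ is the preimage of $B$. It remains to show $D_{H'}=0$.

If $B$ is trivial, then $H'=H^0$ and $\underline *=\operatorname{colim}_i\underline{H^0/J_i}$. Each $H^0/J_i$ maps to $\Theta$, so $D_{H'}=0$.

Otherwise $H'=H^0\rtimes\langle\phi\rangle$ with $\phi$ block diagonal. Define $\chi\colon H'\to\mathbb Z$ by $\chi(H^0)=0$ and $\chi(\phi)=1$. By Lemma 3.3 it suffices to show that $D_{H'}$ kills $\Lambda_\pm$, since $Z$ maps to $\Lambda_+$. By symmetry we consider $\Lambda_+$.

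Let $\Gamma^i$ be the graph with vertex set $H'/J_i$ and edge set $H'/(J_i\cap\phi J_i\phi^{-1})$, where the edge given by $h$ goes from $hJ_i$ to $h\phi J_i$. Then $\underline{\Lambda_+}=\operatorname{colim}_i\underline{\Gamma^i}$. Choose $x=x_t$ such that $J_i$ fixes both $x$ and $\phi x$, and let $\ell=d(x,\phi x)$. The assignments $h\mapsto h[x,\phi x]$ on vertices and $h\mapsto h[x,\phi^2x]$ on edges define a map $\Gamma^i\to\Gamma_\ell(X)$. So $D_{H'}$ kills each $\Gamma^i$, and hence $\Lambda_+$. ∎

### 5.B. Good functors

**Definition 5.3.** A localizing functor $E$ is *good* if, for all $\mathcal M$ and $Q$, the maps
$$E(\mathcal M\otimes Q^{\mathrm{rec}})\to E(\mathcal M\otimes Q)\qquad\text{and}\qquad\operatorname*{colim}_{[n]}E(\mathcal M\otimes\Theta^{n+1})\to E(\mathcal M)$$
are equivalences.

By Lemma 3.1 and Theorem 5.1, $K(G;-)$ is good. Good functors are closed under colimits, fibers and precomposition with $-\otimes Q$. In particular $\mathrm{Asm}$ is good, and $\mathsf R_\Gamma E$ is good if $E$ is.

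If $E$ is good for a closed subgroup $H$, then $E(-|_H)$ is good for $G$. This follows from Lemma 2.6, because the $H$-recurrent parts of $Q$ and of $Q^{\mathrm{rec}}$ agree.

**Proposition 5.4.** *Let $Y\subseteq X$ be nonempty, closed, convex and $G$-invariant. A good functor that kills all proper $G$-sets and all $\Gamma_\ell(Y)$ is zero.*

*Proof.* It suffices to show that the functor kills $\Theta$, hence that it kills each $\Gamma_\ell(X)^{\mathrm{rec}}$. The isolated vertices of this graph form a proper $G$-set.

A recurrent edge lies on an axis of an element of $G$. Along this axis the distance to $Y$ is convex and periodic, hence constant. By the Sandwich Lemma [BH, II.2.12], the nearest point projection to $Y$ is isometric on the axis. So the projection maps the rest of $\Gamma_\ell(X)^{\mathrm{rec}}$ to $\Gamma_\ell(Y)$. ∎

## 6. The splitting

We say that $g$ *advances* a $G$-category $Q$ if there is a morphism $x\to gx$ for some object $x$. Identity morphisms are allowed.

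**Lemma 6.1.** *Let $E$ be good. If no element that is periodic for $\Gamma$ advances $Q$, then $\mathsf R_\Gamma E$ kills $Q$. Equivalently, $\mathsf R_\Gamma(E(-\otimes Q))=0$.*

*Proof.* The hypothesis implies $(\Gamma\times Q)^{\mathrm{rec}}=(\Gamma_0\times Q)^{\mathrm{rec}}$. ∎

Let $Y$ be as in Proposition 5.4. Consider a family of $G$-graphs $\Gamma^i$, $i\in I$, each a disjoint union of subgraphs of the $\Gamma_\ell(Y)$. Call the family *separating* if the following two conditions hold.

- Apart from isolated vertices, each $\Gamma_\ell(Y)^{\mathrm{rec}}$ is a subgraph of $\bigsqcup_i\Gamma^i$.
- No element of $G$ is periodic for two different $\Gamma^i$.

For a separating family, Proposition 5.4 gives the following test.

**(6.2)** *A map of good functors is an equivalence if it becomes one after precomposing with $-\otimes T$ for each $T\in\mathrm{Or}(G)$, and after applying each $\mathsf R_{\Gamma^i}$.*

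**Theorem 6.3.** *For a separating family there are good functors $\mathrm{Nil}_i$ with maps to $K(G;-)$ such that:*

(a) *$\mathrm{Nil}_i$ kills proper $G$-sets and all $\Gamma^j$ with $j\ne i$;*

(b) *$\mathsf R_{\Gamma^i}\mathrm{Nil}_i\to\mathsf R_{\Gamma^i}K(G;-)$ is an equivalence;*

(c) *$\mathrm{Asm}\oplus\bigoplus_i\mathrm{Nil}_i\to K(G;-)$ is an equivalence.*

*Proof.* Write $\Gamma=\Gamma^i$ and $\mathsf R=\mathsf R_\Gamma$. Put $E_0=K(G;-)$ and $E_{n+1}=\operatorname{cofib}(\mathsf RE_n\to E_n)$. Define
$$\mathrm{Nil}_i=\operatorname{fib}\big(E_0\to\operatorname{colim}_nE_n\big).$$
This functor is built from the $\mathsf RE_n$ by extensions and a sequential colimit, so it is good.

(a) Periodic elements of $\Gamma$ are hyperbolic. They therefore advance no proper $G$-set, and by separation they advance no $\Gamma^j$ with $j\neq i$. Apply Lemma 6.1.

(b) Let $E$ be good. The map $E(\mathcal M\otimes\Gamma\otimes\Gamma)\to E(\mathcal M\otimes\Gamma)$ that collapses the second factor is split surjective, by the diagonal. It respects the splitting defined by the first factor. So
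$$\mathsf R\big(E(-\otimes\Gamma)\big)=\mathsf R\mathsf RE\oplus\mathsf R\big(E(-\otimes\Gamma_0)\big)\longrightarrow\mathsf RE$$
is surjective on homotopy groups. The second summand vanishes by Lemma 6.1. Taking $E=E_n$, we see that $\mathsf RE_n\to\mathsf RE_{n+1}$ is zero on homotopy groups. Hence $\mathsf R(\operatorname{colim}E_n)=0$.

(c) We use (6.2). The assembly map is an equivalence on $\mathcal M\otimes S$ for $S\in\mathrm{Or}(G)$. Indeed, $K(\mathcal M[-])$ preserves disjoint unions of proper $G$-sets, and $\underline S=\operatorname{colim}_T\underline{T\times S}$ as presheaves. Moreover $\mathsf R_{\Gamma^i}\mathrm{Asm}=0$ by Lemma 6.1. Together with (a) and (b), this proves (c). ∎

*Proof of Theorem 1.5.* Apply Theorem 6.3 with $Y=X$ and the single graph $\bigsqcup_\ell\Gamma_\ell(X)$. ∎

## 7. Identification of the summands

### 7.A. Directions in the building

Now let $G$ be connected reductive, with extended building $Y$. Choose a faithful representation $V$. By Landvogt's theorem [La], there is a $G$-equivariant embedding $Y\to X$ that is isometric for a suitable normalization of the metric on $Y$. So Sections 5 and 6 apply to $Y$.

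We use the following standard facts [Ti, KP].

- Every geodesic lies in an apartment and has a *direction* $\nu$, a ray in the closed dominant chamber.
- The endpoints of the rays of direction $\nu$ form one orbit $G\xi$. The stabilizer of $\xi$ is the parabolic subgroup $P=MN$ attached to $\nu$.
- The extended building of $M$ is a subspace $Y_M=\mathbb R\times Y'$ of $Y$, whose lines $\mathbb R\times\{y\}$ point towards $\xi$. We have $Y=NY_M$. Each $n\in N$ fixes a subray towards $\xi$ of each of these lines.
- An element of $M$ can translate such a line nontrivially only if $\nu$ is rational.

Rational directions correspond to the elements of $\mathcal D$. For these, $z=z_\nu$ translates the lines away from $\xi$, and $\overline M=M/z^{\mathbb Z}$ acts on the CAT(0) space $Y'$ with compact open stabilizers.

It follows that every ray to $\xi$ eventually runs along exactly one line $\mathbb R\times\{y\}$. This defines a $P$-map from the set of rays ending at $\xi$ to $Y'$, where $N$ acts trivially on $Y'$. If $g=mn\in P$ fixes $y\in Y'$, then $g$ acts on the end of the line at $\xi$ by the same translation as $m$.

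In particular, a hyperbolic $g$ with $g^+=\xi$ exists only for rational $\nu$. In that case choose a continuous homomorphism $\chi\colon P\to M\to\mathbb Z$ with $\chi(z)<0$. On the stabilizer of $y$, translation length towards $\xi$ is a positive multiple of $\chi$. We obtain:

**(7.1)** *An element $g\in P$ is hyperbolic with $g^+=\xi$ if and only if it fixes a point of $Y'$ and $\chi(g)>0$. If it fixes a point of $Y'$ and $\chi(g)=0$, it is elliptic.*

Let $\Gamma^\nu\subseteq\bigsqcup_\ell\Gamma_\ell(Y)$ consist of the geodesics of direction $\nu$. For irrational $\nu$ it has no recurrent edges. Since $g^+$ determines the direction, the $\Gamma^\nu$ with $\nu\in\mathcal D$ form a separating family. Theorem 6.3 gives
$$K(G;-)\simeq\mathrm{Asm}\oplus\bigoplus_{\nu\in\mathcal D}\mathrm{Nil}_\nu.\tag{7.2}$$

Fix $\nu\in\mathcal D$. Let $\Gamma^+\subseteq\Gamma^\nu$ be the full subgraph on the segments that extend to a ray ending at $\xi$. Let $\Gamma^-$ be the full subgraph on the remaining vertices. No edge leads from $\Gamma^-$ to $\Gamma^+$, so every $P$-recurrent edge of $\Gamma^\nu$ lies in one of the two.

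Put $\Gamma'=\Gamma^-\sqcup\bigsqcup_{\mu\ne\nu}\Gamma^\mu$. Periodic elements satisfy $g^+=\xi$ for $\Gamma^+$ and $g^+\ne\xi$ for $\Gamma'$. So $\{\Gamma^+,\Gamma'\}$ is a separating family for $P$, and
$$K(P;-)\simeq\mathrm{Asm}\oplus\mathrm{Nil}_+\oplus\mathrm{Nil}'.$$

### 7.B. The parabolic subgroup

Let $\mathcal N$ be a coefficient system for $P$. For $T\in\mathrm{Or}(\overline M)$, viewed as a $P$-set, put
$$NK(T;\mathcal N)=\big(\mathsf R_{\Lambda_+}K(P;-)\big)(\mathcal N\otimes T),$$
where $\Lambda_+$ is formed using $\chi$. We define $NK_\nu(C;\mathcal M)=NK(M/C;\mathcal M|_P)$.

This is the Farrell Nil-spectrum described in the introduction. To see this, consider one $P$-orbit of vertices of $M/C\times\Lambda_+$. It is isomorphic to $P/C^0N$, and the full subcategory on it is the path category of a line graph whose shift is given by $\phi$. By Lemma 2.2 this subcategory induces a fully faithful functor on $\mathcal N[-]$. The quotient belongs to the graph on the remaining vertices, which has no recurrent edges. So by Lemma 3.1 the reduced parts agree.

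**Proposition 7.3.** *The natural map*
$$\Psi:=\operatorname*{colim}_{T\in\mathrm{Or}(\overline M)}NK(T;-)\to K(P;-)\to\mathrm{Nil}_+$$
*is an equivalence.*

*Proof.* Both functors are good, so we use (6.2). Both kill proper $P$-sets; for $\Psi$ this follows from Lemma 6.1.

An element that advances $T\times\Lambda_+$ has image in a compact subgroup of $\overline M$. It therefore fixes a point of $Y'$, and it has $\chi\ge0$. By (7.1) it is not periodic for $\Gamma'$. So $\mathsf R_{\Gamma'}\Psi=0$ by Lemma 6.1, and also $\mathsf R_{\Gamma'}\mathrm{Nil}_+=0$.

It remains to show that both maps in
$$\Psi\to\mathsf R_{\Lambda_+}K(P;-)\to K(P;-)$$
become equivalences after applying $\mathsf R_{\Gamma^+}$.

The cofiber of the first map kills each object of $\mathrm{Or}(\overline M)$, by the argument used for Theorem 6.3(c). Hence it kills $Y'$, regarded as a discrete $P$-set. The graph $\Gamma^+$ maps to this set, so it is killed as well.

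Periodic elements of $\Gamma^+$ have $\chi>0$ by (7.1). So $\mathsf R_{\Gamma^+}K(P;-)$ kills $\Lambda_-$, $Z$ and the vertex set $\mathbb Z$, by Lemma 6.1. Lemma 3.3 now gives the claim for the second map. ∎

### 7.C. Restriction to the parabolic subgroup

Since $G/P$ is compact, Lemma 2.6 gives a natural map
$$\theta\colon\mathrm{Nil}_\nu(\mathcal M)\to K(G;\mathcal M)\to K(P;\mathcal M|_P)\to\mathrm{Nil}_+(\mathcal M|_P).$$

**Proposition 7.4.** *The map $\theta$ is an equivalence.*

*Proof.* Source and target are good functors for $G$. Both kill proper $G$-sets and all $\Gamma^\mu$ with $\mu\ne\nu$. By (6.2) we need only consider $\mathsf R_{\Gamma^\nu}\theta$.

By Lemma 3.1, the reduced part of $K(\mathcal M|_P[\Gamma^\nu])$ is the sum of the reduced parts for $\Gamma^+$ and $\Gamma^-$. By Theorem 6.3, projection to $\mathrm{Nil}_+$ is projection to the first summand. This projection is induced by restriction from $\Gamma^\nu$ to $\Gamma^+$. Indeed, restriction preserves the free objects at vertices of $\Gamma^+$ and annihilates those at vertices of $\Gamma^-$.

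We may treat each length $\ell$ separately. So we must show that the restriction functor
$$\mathcal M[\Gamma^\nu_\ell]\to\mathcal M|_P[\Gamma^+_\ell]\tag{7.5}$$
is an equivalence on reduced K-theory.

For $r\ge1$ let $\Gamma^{(r)}$ be the graph whose vertices are the geodesics of direction $\nu$ and length $r\ell$, and whose edges are those of length $(r+1)\ell$. So $\Gamma^{(1)}=\Gamma_\ell^\nu$ and $\Gamma^{(r+1)}_0=\Gamma_1^{(r)}$. Passing to initial segments gives graph maps $\Gamma^+_\ell\to\Gamma^{(r+1)}\to\Gamma^{(r)}$.

For a vertex $a$ of $\Gamma^{(1)}$, let $\Omega_a\subseteq G/P$ be the set of endpoints of the rays that begin with $a$. It is $G_a$-invariant, hence a finite union of compact open $G_a$-orbits. Every geodesic extends to a ray, and a ray is determined by its origin and its endpoint. It follows that $a$ has finitely many extensions of each length, and that $\Omega_a$ is the inverse limit of these finite sets. Thus $\lim_r\Gamma_0^{(r)}=G\times_P(\Gamma^+_\ell)_0$, and
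$$\operatorname{colim}_r\mathcal M[\Gamma^{(r)}_0]\simeq\mathcal M|_P[(\Gamma_\ell^+)_0].$$

The edges ending at a vertex correspond to its backward extensions by length $\ell$, and these depend only on an initial segment. So by base change all these restriction functors commute with $\Phi=t_!s^*$. Maps between free algebras are given by $\bigoplus_n\hom(c,\Phi^nc')$, and we conclude that
$$\operatorname{colim}_r\mathcal M[\Gamma^{(r)}]\simeq\mathcal M|_P[\Gamma_\ell^+].$$

Finally, apply Lemma 3.2 to $a=s^*$ and $b=t_!$ for $\Gamma^{(r)}$. The functor $s^*$ preserves compact objects because $s$ is finite-to-one. By base change, $s^*t_!$ is the endofunctor defining $\Gamma^{(r+1)}$, and $\bar a$ is the transition functor of the colimit. So every transition functor is an equivalence on reduced K-theory, and so is (7.5). ∎

*Proof of Theorem 1.4.* Combine (7.2) with Propositions 7.3 and 7.4. ∎

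## 8. Hecke algebras

*Proof of Corollary 1.1.* Let $R$ contain $1/p$. For a closed subgroup $H\subseteq G$, let $\mathcal M_H$ be the coefficient system of the Hecke category $\mathcal B'(H;R)$ of [BL, Section 3]. Its value at $H/J$ consists of the perfect complexes of smooth $R$-representations of $J$. By Lemma 2.7, the same description holds for $\mathcal M_H[H/J]$ when $J$ is any open subgroup.

Restriction of representations identifies $\mathcal M_G|_P$ with $\mathcal M_P$. Indeed, for $J\subseteq P$ compact open, the generators $R[J/J']$, with $J'$ open, normal and pro-$p$, extend to compact open subgroups of $G$ containing $J$. So do the maps between them.

The spectrum $NK(T;\mathcal M_P)$ depends functorially only on $\mathcal M_P[T\times\mathbb Z]$ with its shift. Taking $N$-coinvariants is exact, preserves finitely generated projectives, and commutes with induction. It therefore gives a map
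$$NK(T;\mathcal M_P)\to NK(T;\mathcal M_M),$$
natural in $T\in\mathrm{Or}(\overline M)$. For $T=M/C$ the target is $NK_\nu(C;R)$. We show that this map is an equivalence.

Filter $N$ by the weights of $\nu$. By induction it suffices to treat coinvariants under a $C$-stable central vector subgroup $N'$ of a quotient of $N$. We continue to call this quotient $N$.

The element $\phi$ contracts $N'$. Start with a $C^0$-stable compact open subgroup of $N'$ and add its conjugates by the positive powers of $\phi$. The result is a $C^0$-stable compact open subgroup $N'_0$ whose conjugates $N'_i=\phi^iN'_0\phi^{-i}$ decrease with $i$. They have trivial intersection and union $N'$.

Each $N'_i$ is normal in $C^0N$. So the idempotents $e_{N'_{i+1}}-e_{N'_i}$ act centrally on smooth representations of $C^0N$. A representation has zero $N'$-coinvariants if and only if it is the direct sum of their images. We obtain a $\phi$-equivariant Karoubi sequence
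$$\bigoplus_{i\in\mathbb Z}\mathcal J_i\to\operatorname{Perf}\mathcal H(C^0N;R)\to\operatorname{Perf}\mathcal H(C^0N/N';R)$$
in which $\phi$ shifts the summands $\mathcal J_i$ by one.

The Nil-spectrum takes such sequences to fiber sequences, by Lemma 2.3(c) for the group $\mathbb Z$. On the first term it vanishes, because the free algebras on the $\mathcal J_i$ form a semiorthogonal decomposition. This proves the claim, and the corollary follows from Theorem 1.4. ∎

**Remark 8.1 (Regular coefficients).** Suppose that $\mathcal M$ comes from a Hecke category $\mathcal B$ satisfying (Reg). Then every $\mathcal B[G/U]_\oplus[\mathbb Z^d]$ is regular coherent, so every $\mathcal M(G/U)[\mathbb Z^d]$ has a bounded t-structure.

Restriction is t-exact. Induction is t-exact as well. As in Lemma 2.7, for $B$ of small support, the value of $f_!c$ at $(B,y)$ is the sum of the values of $c$ at the $(B,x)$ with $x\in f^{-1}(y)$.

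The category $\mathcal C=\mathcal M|_P[P/C^0N]$ is obtained by filtered colimits along such functors. So every $\mathcal C[\mathbb Z^d]$ has a bounded t-structure for which $\phi$ is t-exact. By [KK, Theorem B and Corollary C], the Nil-spectrum of a t-exact autoequivalence of a category with a bounded t-structure has no homotopy in positive degrees. The Bass–Heller–Swan splitting makes the $d$-fold suspension of the Nil-spectrum of $\mathcal C$ a retract of that of $\mathcal C[\mathbb Z^d]$.

Hence $NK_\nu(C;\mathcal M)=0$. Theorem 1.4 then gives the main theorem of [BL] for connected groups. The general case follows from the inheritance to closed subgroups stated there.
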